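\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Zsv}{\mathcal{Z}^{\rm sv}}
\newcommand{\Jeq}{J^{\rm eqv}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{Im}}
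\newcommand{\re}{\operatorname{Re}}
\newcommand{\reg}{{\rm reg}}

\begin{document}
\title{Torus actions and modular graph functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Zerbini and of D'Hoker, Green, G\"urdo\u{g}an and Vanhove that all coefficients in the expansion of a modular graph function at the cusp are single-valued multiple zeta values. We also prove the conjecture of Broedel, Schlotterer and Zerbini that the Laurent polynomial of a modular graph function is the single-valued projection of its open string counterpart. Both results are obtained in every genus, at every maximally degenerate curve. The tool is a Stokes formula for singular forms on a degenerating curve, based on local torus actions on configuration spaces.

We then show that every modular graph function is an equivariant iterated Eisenstein integral, as conjectured by Brown.
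\end{abstract}

\maketitle

\section{Introduction}

The low energy expansion of closed string amplitudes in genus one is built from \emph{modular graph functions} \cite{DGGV}. Let $E_\tau=\C/(\Z+\tau\Z)$, and let $G(z,w)$ be the Green function of $E_\tau$ with singularity $-\log|z-w|^2$ and mean zero. A graph $\Gamma$ with vertices $1,\dots,n$, in which no edge joins a vertex to itself, defines the modular invariant function
\[
D_\Gamma(\tau)=\int_{E_\tau^n}\ \prod_{(i,j)\in E\Gamma}G(z_i,z_j)\ \prod_{i=1}^n\frac{d^2z_i}{\im\tau}.
\]
Put $q=e^{2\pi i\tau}$. For $0<q<1$ the curve $E_\tau=\C^*/q^\Z$ contains the circle $\beta=\R_{>0}/q^\Z$. Let $G^o$ be the restriction of $\frac12G$ to $\beta\times\beta$, shifted by a constant so as to have mean zero. The open string counterpart of $D_\Gamma$ is the \emph{B-cycle graph function} $B_\Gamma$ of \cite{BSZ}, which is the mean of $\prod G^o(z_i,z_j)$ over $\beta^n$. These functions have expansions \cite{Z,BSZ}
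\begin{equation}\label{eq:exp}
D_\Gamma=\sum_{j,k\geq0}\sum_m d_{jkm}\,q^j\bar q^k(\log|q|^2)^m,\qquad
B_\Gamma=\sum_{j\geq0}\sum_m b_{jm}\,q^j(\log q)^m,
\end{equation}
where $m$ runs over a finite set of integers.

Multiple zeta values $\zeta(\mathbf k)$ are the values at $1$ of multiple polylogarithms. The values at $1$ of Brown's single-valued multiple polylogarithms \cite{B1} are denoted by $\zeta_{\rm sv}(\mathbf k)$, and they span a $\Q$-algebra $\Zsv$ \cite{B3}. For instance, $\zeta_{\rm sv}(2)=0$ and $\zeta_{\rm sv}(3)=2\zeta(3)$. Let
\[
\cR\subset\R\times\R
\]
be the $\Q$-span of $(1,1)$ and of the pairs $(\zeta(\mathbf k),\zeta_{\rm sv}(\mathbf k))$. It is a ring, since both entries obey the shuffle product. We say that $a'$ is a \emph{single-valued projection} of $a$ if $(a,a')\in\cR$. Equivalently, $a$ and $a'$ are the period and the single-valued period of one motivic multiple zeta value.

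Three conjectures describe the structure of the functions $D_\Gamma$.
\begin{enumerate}
\item[(I)] All coefficients $d_{jkm}$ lie in $\Zsv$ (Zerbini \cite{Z}; D'Hoker, Green, G\"urdo\u{g}an and Vanhove \cite{DGGV}).
\item[(II)] The coefficient $d_{00m}$ is a single-valued projection of $b_{0m}$ (Broedel, Schlotterer and Zerbini \cite{BSZ}).
\item[(III)] The function $D_\Gamma$ belongs to the algebra of equivariant iterated Eisenstein integrals, with $\log|q|$ inverted (Brown \cite{B4}; see also \cite{DDD}).
\end{enumerate}
The genus zero analogue of (I) and (II) was conjectured by Stieberger \cite{St} and established in \cite{BD,SS,VZ}. In genus one, Zerbini \cite{Z} showed that the $d_{jkm}$ are cyclotomic multiple zeta values. The coefficients $d_{00m}$ are known to lie in $\Zsv$ for graphs with two vertices \cite{ZZ,DG} and for graphs with two loops \cite{DD}. Zagier and Zerbini \cite{ZZ} proved (II) for graphs with two vertices. In unpublished work, Panzer announced that $D_\Gamma$ is a combination of iterated Eisenstein integrals and their conjugates, with multiple zeta values as coefficients. Differential equations which lead to such combinations are studied in \cite{GKS}, and \cite{DDD,GKMSV} contain much evidence for the conjectures. In genus two, odd zeta values were found in the degenerations of particular integrals \cite{DGP}. As far as we know, none of the three conjectures has been proved for general graphs, and there has been no general result of this kind in higher genus.

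The difficulty with (I) and (II) is the following. When the integrand is expanded in $q$, its coefficients have poles of growing order at the node, and their integrals diverge. One can cut the curve into pieces on which the expansion converges. But integrals over such pieces are no longer single-valued periods, and so the property in question is lost.

Our first result, Theorem \ref{thm:stokes}, computes the expansion of an integral over a degenerating curve in terms which do not involve the cuts. Theorem \ref{thm:push} uses it to show that a certain class of functions on configuration spaces is stable under integration over one point. Theorems \ref{thm:sv} and \ref{thm:openclosed} are the versions of (I) and (II) for arbitrary genus. The second of them covers all powers of $q$, and not only the leading term. Finally, Theorem \ref{thm:final} states that (I), (II) and (III) hold for every graph.

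The method has a parallel in the work of Alekseev, Rossi, Torossian and Willwacher on the logarithmic formality morphism \cite{ARTW}. They noticed that a torus acts near each boundary stratum of a configuration space by rotating clusters of points, and that this action controls the boundary terms in the Stokes formula for singular forms. A cluster of points is a rational tail of a stable curve, and rotating the cluster amounts to twisting the node which attaches the tail. We use such twists at \emph{all} nodes, including those which carry the genus. On a neck $\xi\xi'=t$ the twist
\[
(\xi,\xi')\mapsto(e^{i\phi}\xi,e^{-i\phi}\xi')
\]
acts along the curve. Only the invariant part of the integrand contributes to the integral. All its terms are absorbed by regularized integrals over the two adjacent spheres, except for the term of type $dr/r$, which gives a polynomial in $\log|t|^2$. An integral over a real oval has a decomposition of the same shape, and the two can be compared term by term.

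On the spheres we integrate with single-valued primitives. This technique is due to Brown \cite{B1,B2} and Schnetz \cite{Sc}, and it was applied to genus zero amplitudes in \cite{SS,VZ}. The general shape of expansions of fibre integrals goes back to Barlet \cite{Ba}.

Section \ref{sec:stokes} contains the Stokes formula. Section \ref{sec:conf} describes charts on configuration spaces and the Green function in these charts. Section \ref{sec:polylog} collects the facts on polylogarithms that we need. In Section \ref{sec:string} we prove the results valid in every genus, and in Section \ref{sec:genusone} we return to genus one.

\section{Regularized Stokes formula on plumbed curves}\label{sec:stokes}

This section is purely analytic. We first treat a single sphere, and then a family of spheres joined by thin necks.

A function of complex variables $t_1,\dots,t_r$, and possibly of further parameters, is of \emph{logarithmic type} in $t$ if near $t=0$ it is a polynomial in $\ell_e=\log|t_e|^2$ with real-analytic coefficients. It then has a unique expansion in the monomials $t^j\bar t^k\ell^m$, where $j,k,m$ are multi-indices. We use the same term for functions of real variables $t_e$ of fixed signs. In the real case $\ell_e$ stands for $\log|t_e|$, and the monomials are $t^j\ell^m$.

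A function $f$ of one variable $\xi$ is \emph{tame} if $|\xi|^{2N}f$ is of logarithmic type for some $N$. We write $\Reg f$ for the coefficient of the monomial $1$ in its expansion.

Consider finitely many points $h$ of $\PP^1$, each with a M\"obius coordinate $\xi_h$ vanishing at $h$. Let $\alpha$ be a $2$-form which is smooth elsewhere and has tame coefficients at these points. Its integral over $\{|\xi_h|\geq\epsilon\text{ for all }h\}$ has an expansion in $\epsilon$ and $\log\epsilon$. We denote the constant term by $\int^\reg\alpha$. Regularized integrals over discs, and over real arcs between the points $h$, are defined in the same way. They agree with the usual integrals when these converge absolutely.

\begin{prop}\label{prop:sphere}
Let $\varphi$ be a $(0,1)$-form which is smooth away from the points $h$, and which equals $\varphi_h\,d\log\bar\xi_h$ near $h$, with $\varphi_h$ tame. Let $F$ be a smooth function on a real arc from $h$ to $h'$, tame at both ends. Then
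\[
\frac{i}{2\pi}\int^\reg_{\PP^1}d\varphi=-\sum_h\Reg_h\varphi_h,\qquad
\int^\reg_{[h,h']}dF=\Reg_{h'}F-\Reg_hF .
\]
\end{prop}

\begin{proof}
By the ordinary Stokes formula, the first integral with cutoff $\epsilon$ is minus the sum of the averages of the $\varphi_h$ over the circles $|\xi_h|=\epsilon$. Averaging keeps the rotation invariant monomials $|\xi|^{2j}(\log|\xi|^2)^m$. Only the one with $j=m=0$ contributes to the constant term. The second formula is immediate.
\end{proof}

Now let $C_s$ be an analytic family of nodal curves with marked points, whose normalized components $\PP_v$ are spheres. A \emph{flag} is a marked point or a branch of a node. Choose a M\"obius coordinate $\xi_h$ at every flag. For a node $e$ we abbreviate its two coordinates to $\xi,\xi'$, and we put $\lambda=\log|\xi|^2$ and $\lambda'=\log|\xi'|^2$. The \emph{plumbed curve} $C_{s,t}$ is obtained by replacing a neighborhood of each node by the neck
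\[
\{\xi\xi'=t_e,\quad |\xi|\leq\rho,\ |\xi'|\leq\rho\}.
\]
On the neck we have $\lambda+\lambda'=\ell_e$.

\begin{defi}
A fibrewise $2$-form $\alpha$ on the curves $C_{s,t}$ is \emph{regularizable} if it has the following local shapes.
\begin{itemize}
\item Away from the flags it is $f\,dz\wedge d\bar z$, with $f$ of logarithmic type in $t$.
\item Near a marked point it is $f\,d\xi_h\wedge d\bar\xi_h$, with $f$ of logarithmic type in $(\xi_h,t)$.
\item On the neck $e$ it is $f_e\,d\log\xi\wedge d\log\bar\xi$, with $f_e$ of logarithmic type in $\xi,\xi'$ and the $t_{e'}$, $e'\neq e$.
\end{itemize}
\end{defi}

Let $\alpha_v$ be the expansion of $\alpha$ on $\PP_v$ in the monomials $t^j\bar t^k\ell^m$. Its coefficients are $2$-forms on $\PP_v$. They are tame at the flags, as one sees by substituting $\xi'=t_e/\xi$ in $f_e$. Let $\langle f_e\rangle(\lambda,\lambda')$ be the sum of those terms of $f_e$ whose monomial in $\xi,\xi',\bar\xi,\bar\xi'$ has the form $(\xi\xi')^j(\bar\xi\bar\xi')^k=t_e^j\bar t_e^k$.

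Suppose next that the components, the flags, the coordinates and the parameters $t_e$ are real. An oriented component $\beta$ of the real locus of $C_{s,t}$ is called an \emph{oval}. It consists of \emph{arcs} $a$ between consecutive flags of the spheres, and of \emph{passages} $b$ through the necks. We put $\varepsilon_b=1$ if $|\xi|$ increases along $b$, and $\varepsilon_b=-1$ otherwise. A $1$-form $\alpha^o$ on $\beta$ is regularizable if it has the local shapes $f\,dz$, $f\,d\xi_h$ and $f_b\,d\log\xi$, with coefficients of real logarithmic type. The expansions $\alpha^o_a$ and $\langle f_b\rangle$ are defined as above, now with $\lambda=\log|\xi|$ and $\lambda'=\log|\xi'|$.

\begin{thm}\label{thm:stokes}
The integrals of regularizable forms $\alpha$ and $\alpha^o$ are of logarithmic type in $t$. Their expansions are
\begin{align}
\frac{i}{2\pi}\int_{C_{s,t}}\alpha&=\sum_v\frac{i}{2\pi}\int^\reg_{\PP_v}\alpha_v+\sum_e\int_{\ell_e}^0\langle f_e\rangle(\lambda,\ell_e-\lambda)\,d\lambda,\label{eq:closed}\\
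\int_\beta\alpha^o&=\sum_a\int^\reg_a\alpha^o_a+\sum_b\varepsilon_b\int_{\ell_{e(b)}}^0\langle f_b\rangle(\lambda,\ell_{e(b)}-\lambda)\,d\lambda,\label{eq:open}
\end{align}
where $e(b)$ is the neck which contains $b$.
\end{thm}

\begin{proof}
We work near a fixed value of $s$. Take $\rho$ so small that all the power series at the flags converge absolutely on polydiscs of radius $2\rho$. On the complement of the necks, the expansion in $t$ can be integrated term by term. It remains to treat one neck, and we drop the index $e$.

We have $\frac{i}{2\pi}d\log\xi\wedge d\log\bar\xi=d\lambda\wedge\frac{d\arg\xi}{2\pi}$. Consider a term
\[
\xi^j\bar\xi^k\,\xi'^{j'}\bar\xi'^{k'}\,u(\lambda,\lambda')
\]
of $f_e$, where $u$ is a polynomial of bounded degree. If this term is not invariant under the twist, its integral over the neck vanishes, and so do its regularized integrals over the discs $|\xi|\leq\rho$ and $|\xi'|\leq\rho$. Otherwise $j-j'=k-k'=r$, and the term equals
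\[
t^{j'}\bar t^{k'}e^{r\lambda}u=t^j\bar t^ke^{-r\lambda'}u .
\]
It has to be integrated over $\ell-\lambda_0\leq\lambda\leq\lambda_0$, where $\lambda_0=\log\rho^2$.

If $r\neq0$, it has a primitive of the same form, with $u$ replaced by $\tilde u=(r+\p_\lambda-\p_{\lambda'})^{-1}u$. The integral is
\[
t^{j'}\bar t^{k'}\rho^{2r}\,\tilde u(\lambda_0,\ell-\lambda_0)-t^j\bar t^k\rho^{-2r}\,\tilde u(\ell-\lambda_0,\lambda_0).
\]
These two summands are the regularized integrals of the term over the two discs. If $r=0$, we write
\[
\int_{\ell-\lambda_0}^{\lambda_0}=\int_0^{\lambda_0}+\int_{\ell-\lambda_0}^{\ell}+\int_\ell^0 .
\]
The first two integrals on the right are again the regularized integrals over the discs. The third is the contribution of the term to the last sum in \eqref{eq:closed}.

The coefficients of $\tilde u$ are bounded by a fixed multiple of those of $u$. For $|t|\leq\rho^2$, both $|t|^{j'+k'}\rho^{2r}$ and $|t|^{j+k}\rho^{-2r}$ are at most $\rho^{j+k+j'+k'}$. Hence the resulting power series in $t,\bar t$ converge. Adding the discs to the complement of the necks gives \eqref{eq:closed}.

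The proof of \eqref{eq:open} is the same computation, applied to the terms $\xi^j\xi'^{j'}u(\lambda,\lambda')$ with $r=j-j'$.
\end{proof}

\section{Configuration spaces}\label{sec:Config}\label{sec:conf}

In this section we cover the configuration spaces of a degenerating curve by charts to which Theorem \ref{thm:stokes} applies.

\subsection{Strata and charts}
Fix a genus $g\geq1$ and a stable curve $C_0$ of genus $g$ all of whose components are spheres with three flags. It has one marked point if $g=1$, and none otherwise. From now on, each coordinate $\xi_h$ is chosen to take the values $0,1,\infty$ at $h$ and at two other flags of the same sphere. Plumbing $C_0$ with parameters $q=(q_e)$ gives a family $C_q$ over a small polydisc $X_0$. For $g=1$ we take the coordinates $x$ and $1/x$, and we obtain $C_q=\C^*/q^\Z$.

Let $X_{n+1}\to X_n$ be the successive universal stable curves \cite{Kn}. Thus $X_n$ is a complex manifold, proper over $X_0$. It contains the dense open set $X_n^\circ$ of configurations of $n$ distinct points on smooth curves $C_q$, away from the marked point. A \emph{stratum} will always mean a stratum of $X_n$ lying over $q=0$. It has the form
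\[
S=\prod_v\cM_{0,k_v},
\]
where $v$ runs over the components of the corresponding stable curve. We write $\Z[S]$ and $\Q[S]$ for its rings of regular functions. The units of $\Z[S]$ are the products of cross-ratios, up to sign.

Plumbing at all nodes gives coordinates $(s,t)$ on $X_n$ along $S$, which we call a \emph{chart}. A torus acts on the chart by rotating the $t_e$. Plumbing is defined over $\Z[S][[t]]$, and it identifies this ring with the completion of the moduli space along $S$ \cite{IN,I}. We call a function \emph{monomial} in a chart if it is a Laurent monomial in $t$ times a holomorphic function whose Taylor series is a unit of $\Z[S][[t]]$.

Let $p\colon X_n\to X_m$ forget some points and relabel the others. We allow $p$ to be the identity. It maps a stratum $S$ to a stratum $S'$ by a product of forgetful maps. It is defined over $\Z$, and the preimage of the boundary lies in the boundary. Therefore, in any two charts,
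\begin{equation}\label{eq:change}
p^*\Z[S']\subset\Z[S][[t]],\qquad p^*t'_e\ \text{ is monomial and vanishes on }S .
\end{equation}
The same holds for forgetful maps between the compactified spaces $\overline\cM_{0,k}$.

A chart $(s,t)$ of $X_n$ induces charts along all strata of $X_{n+1}$ over $S$. If the new point $z$ moves on $\PP_v$, the stratum $S_v$ is obtained from $S$ by raising $k_v$ by one, and the chart is $(s,z,t)$. If it sits at a marked point $h$, the stratum is a copy of $S$, with chart $(s,\xi_h,t)$. If it sits at a node $e$, the stratum is again a copy of $S$, and the chart is obtained by replacing $t_e$ by the pair $\xi,\xi'$. These are the three kinds of coordinates in the definition of a regularizable form.

\subsection{Abelian differentials}
Let $c$ be an integral $1$-cycle on $C_q$. The necks span a Lagrangian subspace of the first homology. Hence there is a unique holomorphic differential $\omega_c$ such that, on every neck,
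\begin{equation}\label{eq:periods}
\frac1{2\pi i}\oint_{|\xi|=\rho}\omega_c=\text{the signed number of times $c$ crosses the neck with $|\xi|$ increasing.}
\end{equation}
It depends only on the image of $c$ in the homology of the dual graph of $C_0$. Formula \eqref{eq:periods} remains true in every chart of every $X_n$, since each new neck is contractible in $C_q$ or isotopic to an old one.

In every chart, $\omega_c$ extends to a section of the relative dualizing sheaf which is defined over $\Q[S][[t]]$. Indeed, such sections form a locally free module of rank $g$. The left-hand side of \eqref{eq:periods} for a section $f\,d\log\xi$ is $\langle f\rangle$, so the period map is defined over $\Q[S][[t]]$. Modulo $t$ it is the residue isomorphism onto the homology of the dual graph, and so it is invertible.

Choose cycles $c_1,\dots,c_g$ which project to a basis of this homology, and write $\omega_a=\omega_{c_a}$. By the Riemann bilinear relations, the matrix
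\[
Y_{ab}=\frac{i}{2\pi}\int_{C_q}\omega_a\wedge\bar\omega_b=2\re\int_{c_b}\omega_a
\]
is symmetric and positive definite. It is $4\pi$ times the imaginary part of the period matrix. In genus one, $\omega_1=dx/x$ and $Y=-\log|q|^2$.

\subsection{The Green function}
Put $\kappa=\frac{i}{2\pi g}\sum(Y^{-1})_{ab}\,\omega_a\wedge\bar\omega_b$. The Arakelov Green function $G$ is determined by $\frac{i}{2\pi}\p_z\bar\p_zG(x,z)=\kappa-\delta_x$ and $\int G(x,z)\kappa(z)=0$. For $g=1$ it is the function used in the introduction. It is convenient to work with
\[
H(x,y;z,w)=G(x,z)-G(x,w)-G(y,z)+G(y,w),
\]
from which $G$ is recovered by
\begin{equation}\label{eq:GH}
G(x,z)=\iint H(x,y;z,w)\,\kappa(y)\kappa(w).
\end{equation}

\begin{prop}\label{prop:green}
In every chart of $X_4$ there are monomial functions $U$, $U_a$, $V_a$, $U_{ab}$ such that
\[
Y_{ab}=-\log|U_{ab}|^2,\qquad H=-\log|U|^2-\sum_{a,b}\log|U_a|^2\,(Y^{-1})_{ab}\,\log|V_b|^2 .
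\]
\end{prop}

\begin{proof}
We use the classical Schottky products, as in \cite{MD,I}. Plumb the spheres along the universal cover of the dual graph. The result is a domain in $\PP^1$ on which the fundamental group $\Sigma$ of the graph acts by M\"obius transformations, with quotient $C_{s,t}$. Let $x,y,z,w$ be lifts of marked points, where $x,y$ are not in the orbits of $z,w$. Put
\[
\Theta(x,y;z,w)=\prod_{\gamma\in\Sigma}\chi_\gamma,\qquad
\chi_\gamma=\frac{(z-\gamma x)(w-\gamma y)}{(z-\gamma y)(w-\gamma x)} .
\]
Each factor is computed on a finite subtree of spheres, that is, on a family of stable curves of genus zero over $\Z[S][[t]]$. Hence it is monomial. If $N\geq1$ necks separate $\gamma x,\gamma y$ from $z,w$, then $\chi_\gamma-1$ is divisible by the product of their parameters. It is also bounded by $1$ on a polydisc $|t_e|\leq r$ independent of $\gamma$, locally uniformly in $s$, because the two pairs are separated by a long annulus. The Schwarz lemma gives $|\chi_\gamma-1|\leq(\max_e|t_e|/r)^N$. The number of $\gamma$ with a given $N$ is finite and grows at most exponentially. Thus the product converges, formally and analytically, and $\Theta$ is monomial.

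The form $d_z\log\Theta$ descends to $C_{s,t}$, and its residue divisor is $x-y$. Choose $\gamma_a\in\Sigma$ so that a path from $\gamma_ax$ to $x$ projects to the class of $c_a$ in the dual graph. Then $d_z\log\Theta(\gamma_ax,x;z,w)$ is holomorphic on $C_{s,t}$ and has the periods \eqref{eq:periods}, so it equals $\omega_a$. Set
\begin{align*}
U&=\Theta(x,y;z,w),&U_a&=\Theta(x,y;\gamma_az,z),\\
V_a&=\Theta(\gamma_ax,x;z,w),&U_{ab}&=\Theta(\gamma_ax,x;\gamma_bz,z).
\end{align*}
Then $-\log|U_{ab}|^2=2\re\int_{c_b}\omega_a=Y_{ab}$. The functions $U_a$ do not depend on $z$. Replacing $z$ by $\gamma_cz$ multiplies $U$ by $U_c$ and $V_b$ by $U_{bc}$. These multipliers are characters of $\Sigma$, so the proposed expression for $H$ is single-valued in $z$. It is harmonic in $z$ apart from the singularities $-\log|z-x|^2$ and $\log|z-y|^2$, and it vanishes at $z=w$. These properties characterize $H$.
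\end{proof}

\subsection{Real configurations}
Fix a sign for each $q_e$. Let $X_n^\R\subset X_n^\circ$ be the set where the $q_e$ are real with these signs and all $n$ points are real. A \emph{cell} of a stratum $S$ is a connected component $\delta$ of $S(\R)$. Its closure in $\overline S=\prod\overline\cM_{0,k_v}$ is a product of associahedra. In a chart, $X_n^\R$ is a union of \emph{sectors}, each given by a cell $\delta$ and by signs of the $t_e$.

\section{Single-valued polylogarithms}\label{sec:polylog}

In this section $S$ is a product of spaces $\cM_{0,k}$.\footnote{The material of this section is known in substance, see \cite{B1,B2,B3,BD,VZ}. We include proofs because we need to keep track of open and closed coefficients together.} The strata of $\overline S$ have plumbing charts as before. We call its zero-dimensional strata \emph{corners}.

\subsection{Generating series}
Let $\mathfrak p_S$ be the holonomy Lie algebra of $S$ over $\Q$, and let $\varpi_S$ be the Knizhnik--Zamolodchikov form. It is the universal flat logarithmic $1$-form on $S$, and it takes values in the degree one part of $\mathfrak p_S$. We consider group-like solutions of $dI=I\varpi_S$ in the completed enveloping algebra. For a homogeneous rational linear form $w$ on $U\mathfrak p_S$, we call $w(I)$ a \emph{coefficient} of $I$.

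Let $T$ be a stratum of $\overline S$ with chart $(s,t)$. The leading part of $\varpi_S$ along $T$ is $\iota(\varpi_T)+\sum R_e\,d\log t_e$. Here $\iota\colon\mathfrak p_T\to\mathfrak p_S$ is a homomorphism, and the residues $R_e$ commute with each other and with its image. By the Frobenius method, the solutions near $T$ are
\begin{equation}\label{eq:frob}
I=c\;\iota(I_T)\prod_et_e^{R_e}\;P(s,t),\qquad P(s,0)=1.
\end{equation}
Here $c$ is constant, $I_T$ is a solution on $T$, and $P$ is holomorphic with coefficients in $\Q[T][[t]]$. In a real sector we write $|t_e|$ in place of $t_e$. For a corner $b$ of a cell $\delta$, let $I_b$ be the solution on $\delta$ whose expansion at $b$ has constant term $1$. By \eqref{eq:change}, constant terms at a corner do not depend on the chart, since the units of $\Z$ are $\pm1$.

The monodromy $\mu$ of $I_b$ identifies the unipotent completion of $\pi_1(S(\C))$ with $\exp\hat{\mathfrak p}_S$ over $\C$ \cite{Ko}. So does $\bar\mu$. Hence there is an automorphism $\sigma$ with $\sigma\circ\bar\mu=\mu$, and the function
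\[
\cL_b=\sigma(\bar I_b)^{-1}I_b
\]
is single-valued. It satisfies
\begin{equation}\label{eq:KZ}
\p\cL_b=\cL_b\,\varpi_S,\qquad\bar\p\cL_b=-\sigma(\bar\varpi_S)\,\cL_b .
\end{equation}
The local monodromies at $b$ are $e^{2\pi iR_e}$. Therefore $\sigma(R_e)=-R_e$, and $\cL_b$ has constant term $1$ at $b$.

Any two single-valued group-like solutions of the first equation in \eqref{eq:KZ} with logarithmic growth differ by a constant left factor. Indeed, their ratio is antiholomorphic and extends to $\overline S$. We substitute \eqref{eq:frob} in the definition of $\cL_b$ and apply this argument on $T\times(\C^*)^r$, where $r$ is the codimension of $T$. This gives
\begin{equation}\label{eq:svfrob}
\cL_b=\sigma(\bar P)^{-1}\;c'\;\iota(\cL_T)\prod_e|t_e|^{2R_e}\;P
\end{equation}
for a constant $c'$.

Suppose that $I_T$ and $\cL_T$ are normalized at a corner $b'$ of $\overline T$. Then $c$ and $c'$ are the constant terms of $I$ and $\cL_b$ at $b'$. To see this, take the constant term in two stages, first normally to $T$ and then along $T$. Passing from the chart of $T$ to a chart of $b'$ only introduces powers $|u|^{R_e}$ of units $u$ of $\Z[T]$, and these have constant term $1$.

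\begin{lemma}\label{lem:corners}
If $b,b'$ are corners of the same cell, then $I_b=\Phi I_{b'}$ and $\cL_b=W\cL_{b'}$, where $(w(\Phi),w(W))\in\cR$ for all $w$. For arbitrary corners, $\cL_b\cL_{b'}^{-1}$ has coefficients in $\Zsv$. The automorphism $\sigma$ is defined over $\Zsv$.
\end{lemma}

\begin{proof}
For $\cM_{0,4}$, the first statement is the definition of $\zeta$ and $\zeta_{\rm sv}$, extended to all words by the shuffle product. By \eqref{eq:frob} and \eqref{eq:svfrob}, the statement follows whenever $b$ and $b'$ are the ends of an edge of the cell, that is, of a cell of a one-dimensional stratum $T\cong\cM_{0,4}$. Any two corners of a cell are joined by a chain of its edges, and any two corners of $\overline S$ by a chain of edges of cells. This proves the first two statements.

Every boundary divisor contains a corner $b'$. If $R$ is the residue of $\varpi_S$ along it, then comparing the second equations \eqref{eq:KZ} for $b$ and $b'$ gives $\sigma(R)=-WRW^{-1}$, with $W=\cL_b\cL_{b'}^{-1}$. These residues generate $\mathfrak p_S$.
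\end{proof}

\subsection{Two algebras}

\begin{defi}
Let $\cA(S)$ be the span of the functions $w(\cL_b)$ over the ring generated by $\Zsv$, $\Q[S]$ and the complex conjugates of elements of $\Q[S]$. For a cell $\delta$ with corner $b$, let $\cB(\delta)$ be the span of the pairs $(w(I_b),w(\cL_b))$ over $\cR\otimes\Q[S]$.
\end{defi}

The first entry of a pair in $\cB(\delta)$ is a function on $\delta$, and the second belongs to $\cA(S)$. Both spaces are algebras, since the generating series are group-like. By Lemma \ref{lem:corners} they do not depend on $b$. If $S$ is a point, they are $\Zsv$ and $\cR$.

\begin{prop}\label{prop:algebras}
The algebras $\cA$ and $\cB$ have the following properties.
\begin{enumerate}
\item They are stable under pullback by products of forgetful maps, and under derivations of $\Q[S]$. The algebra $\cA(S)$ is also stable under the conjugate derivations. For a unit $u$ of $\Z[S]$, the pair $(\log|u|,\log|u|^2)$ lies in $\cB(\delta)$.
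\item Let $S'\to S$ forget one point $z$, and let $h$ be a flag on the sphere of $z$. Every $f\in\cA(S')$ is tame in $\xi_h$, and $\Reg_hf\in\cA(S)$. Let $\delta'$ be a cell over $\delta$, and let $(f^o,f)\in\cB(\delta')$. Then $f$ contains no negative powers of $\bar\xi_h$. If $h$ is an end of the arc on which $z$ moves in $\delta'$, then $(\Reg_hf^o,\Reg_hf)\in\cB(\delta)$.
\item In the same situation, take one of the $\xi_h$ as the coordinate $z$. Then $\p_z$ is surjective on $\cA(S')$ and on $\cB(\delta')$.
\end{enumerate}
\end{prop}

\begin{proof}
A forgetful map $p$ induces a homomorphism $p_*$ of holonomy Lie algebras. The functions $p^*\cL_{p(b)}$ and $p_*\cL_b$ solve the same equation, and by \eqref{eq:change} they have the same constant term at $b$. So they are equal, and likewise for $I$. Stability under derivations follows from \eqref{eq:KZ} and Lemma \ref{lem:corners}. The pair $(\log|u|,\log|u|^2)$ is a coefficient of degree one. This proves (1).

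For (2), choose $b$ on the divisor $z=h$, whose open stratum is a copy of $S$. Then $c=c'=1$ in \eqref{eq:frob} and \eqref{eq:svfrob}. All the assertions can be read off from these two formulas, because $\sigma$ is defined over $\Zsv$.

For (3), the $dz$-component of $\varpi_{S'}$ is $\sum_aR_a\,dz/(z-a)$, where $a$ runs over the finite flags of the sphere. The $R_a$ generate a free Lie algebra. By the Poincar\'e--Birkhoff--Witt theorem, $U\mathfrak p_{S'}$ is a free right module over its enveloping algebra. Hence, given $w$ and $a$, there is a $w'$ such that $w'(uR_a)=w(u)$ and $w'(uR_{a'})=0$ for all $u$ and all $a'\neq a$. Then
\[
\p_z\,w'(I_b)=\frac{w(I_b)}{z-a},\qquad\p_z\,w'(\cL_b)=\frac{w(\cL_b)}{z-a}.
\]
By partial fractions, every element of $\Q[S']$ is a $\Q[S]$-linear combination of the $1/(z-a)$ plus the $z$-derivative of an element of $\Q[S']$. The derivative term is treated by integration by parts, which lowers the degree of $w$. Finally, conjugates of regular functions are constants for $\p_z$.
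\end{proof}

\section{String integrals}\label{sec:string}

We now combine the previous three sections.

\begin{defi}
A function $f$ on $X_n^\circ$ is \emph{admissible} if, near every point of every stratum $S$, it is of logarithmic type in a chart, and all coefficients of its expansion belong to $\cA(S)$.

Let $f^o$ be a function on $X_n^\R$ which is of logarithmic type in every sector. The pair $(f^o,f)$ is \emph{matched} if $f$ is admissible and, in every sector and for all $j,m$,
\[
\bigl(\text{coefficient of }t^j\ell^m\text{ in }f^o,\ \ \text{coefficient of }t^j\bar t^{\,0}\ell^m\text{ in }f\bigr)\in\cB(\delta).
\]
\end{defi}

Admissible functions form an algebra, and so do matched pairs.

\begin{lemma}\label{lem:pull}
Both notions are independent of the choice of charts, and they are preserved by pullback along forgetful maps $X_n\to X_m$. On $X_4$ the pairs
\[
(\tfrac12Y_{ab},\,Y_{ab})\qquad\text{and}\qquad\bigl(\det(\tfrac12Y)\,\tfrac12H,\ \det(Y)\,H\bigr)
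\]
are matched.
\end{lemma}

\begin{proof}
A monomial function can be written as $U=t^mu_0u_1$, where $u_0$ is a unit of $\Z[S]$ and $u_1\in1+(t)\,\Z[S][[t]]$. In a real sector and in the complex chart we have, respectively,
\[
\log|U|=m\cdot\ell+\log|u_0|+\log u_1,\qquad
\log|U|^2=m\cdot\ell+\log|u_0|^2+\log u_1+\log\bar u_1 .
\]
Thus $(\log|U|,\log|U|^2)$ satisfies the conditions of the definition in the given chart. Together with Proposition \ref{prop:green}, this proves the last statement.

Now consider a map $p$ as in \eqref{eq:change}. The preceding computation applies to $p^*\ell'_e$. The functions $p^*\bar t'_e$ vanish at $\bar t=0$. Finally, let $c$ be a coefficient of the expansion along $S'$. By Taylor's formula, the coefficients of $p^*c$ are obtained from $c$ by applying derivations of $\Q[S']$ and their conjugates, pulling back to $S$, and multiplying by elements of $\Q[S]$ and their conjugates. The terms free of $\bar t$ involve no conjugates, and they are given by the same formulas as in a real sector. We conclude by Proposition \ref{prop:algebras}(1).
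\end{proof}

\begin{thm}\label{thm:push}
Let $c,c'$ be cycles and let $\beta$ be an oval. If $f$ is admissible on $X_{n+1}$, then its fibre integral $\frac{i}{2\pi}\int f\,\omega_c\wedge\bar\omega_{c'}$ is admissible on $X_n$. If $(f^o,f)$ is matched on $X_{n+1}$, then
\[
\Bigl(\int_\beta f^o\,\omega_c,\ \ \frac{i}{2\pi}\int_{C_q}f\,\omega_c\wedge\bar\omega_\beta\Bigr)
\]
is matched on $X_n$.
\end{thm}

\begin{proof}
Fix a chart along a stratum $S$ of $X_n$, and use the induced charts of $X_{n+1}$. In these charts the integrands are regularizable. By Theorem \ref{thm:stokes} the integrals are of logarithmic type, and we have to examine the terms of \eqref{eq:closed} and \eqref{eq:open}.

Recall that the differentials $\omega_c$ are defined over $\Q$. The coefficients of $\langle f_e\rangle$ therefore lie in $\cA(S)$, and so do those of the neck terms in \eqref{eq:closed}. A coefficient of $\alpha_v$ has the form $u\,dz\wedge d\bar z$ with $u\in\cA(S_v)$. By Proposition \ref{prop:algebras}(3), it equals $d(F\,d\bar z)$ for some $F\in\cA(S_v)$. By Propositions \ref{prop:sphere} and \ref{prop:algebras}(2), its regularized integral lies in $\cA(S)$. This proves the first statement.

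For the second statement, fix a sector with cell $\delta$. We only need the terms of \eqref{eq:closed} which are free of $\bar t$. In these terms $\omega_\beta$ may be replaced by its value at $t=0$. By \eqref{eq:periods}, this value on $\PP_v$ is
\[
\omega_\beta|_{t=0}=\sum_{a\subset\PP_v}\nu_a,\qquad\nu_a=d\log\frac{z-h}{z-h'},
\]
where $a$ runs over the arcs of $\beta$ on $\PP_v$, and $a$ goes from $h$ to $h'$. The poles at marked points cancel between consecutive arcs.

Fix an arc $a$. Let $u^o\,dz$ be the coefficient of $t^j\ell^m$ in $f^o\omega_c$ on $a$, and let $u\,dz$ be the coefficient of $t^j\bar t^{\,0}\ell^m$ in $f\omega_c$ on $\PP_v$. The pair $(u^o,u)$ belongs to $\cB(\delta')$, where $\delta'$ is the cell of $S_v$ determined by $\delta$ and $a$. Let $(F^o,F)\in\cB(\delta')$ be a primitive. The function $F$ has no negative powers of $\bar\xi$ at any flag, so only the two poles of $\bar\nu_a$ contribute in Proposition \ref{prop:sphere}. We obtain
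\[
\int_a^\reg u^o\,dz=\Reg_{h'}F^o-\Reg_hF^o,\qquad
\frac{i}{2\pi}\int^\reg_{\PP_v}u\,dz\wedge\bar\nu_a=\Reg_{h'}F-\Reg_hF .
\]
By Proposition \ref{prop:algebras}(2), this pair lies in $\cB(\delta)$. Summing over the arcs matches the first sums in \eqref{eq:closed} and \eqref{eq:open}.

On a neck $e$, the terms of $\langle f_e\rangle$ which are free of $\bar t$ come from the terms of $f_e$ which are free of $\bar\xi$, $\bar\xi'$ and the other $\bar t_{e'}$. In these terms $\bar\omega_\beta$ may be replaced by $(\sum_b\varepsilon_b)\,d\log\bar\xi$, where $b$ runs over the passages of $\beta$ through $e$. The summand with index $b$ is matched with the term $b$ of \eqref{eq:open}, because $(f^o,f)$ is matched in the sector of $X_{n+1}$ which contains $b$.
\end{proof}

Let $\Gamma$ be a graph as in the introduction, and let $\mathbf a,\mathbf b\in\{1,\dots,g\}^n$. The \emph{modular graph tensors} \cite{DS} are the integrals
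\[
D_{\Gamma,\mathbf a,\mathbf b}=\int_{C_q^n}\ \prod_{(i,j)\in E\Gamma}G(z_i,z_j)\ \prod_{k=1}^n\frac{i}{2\pi}\,\omega_{a_k}(z_k)\wedge\bar\omega_{b_k}(z_k).
\]
Contracting their indices with $Y^{-1}$ gives the higher genus modular graph functions, and in particular the Kawazumi--Zhang invariant.

\begin{thm}\label{thm:sv}
Near every maximally degenerate curve of genus $g\geq1$ there is a convergent expansion
\[
(\det Y)^{3|E\Gamma|}\,D_{\Gamma,\mathbf a,\mathbf b}=\sum_{j,k\geq0}P_{jk}\,q^j\bar q^k ,
\]
where the $P_{jk}$ are polynomials of bounded degree in the $\log|q_e|^2$ with coefficients in $\Zsv$. The entries of $Y$ have expansions of the same kind.
\end{thm}

\begin{proof}
By Lemma \ref{lem:pull}, formula \eqref{eq:GH} and Theorem \ref{thm:push}, the function $(\det Y)^3G$ is admissible on $X_2$. We pull it back to $X_n$ once for each edge, take the product, and apply Theorem \ref{thm:push} $n$ times. The result is admissible on $X_0$. The only stratum of $X_0$ is a point, so this is the assertion. For $Y$, apply Theorem \ref{thm:push} to $f=1$.
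\end{proof}

\begin{thm}\label{thm:openclosed}
Let $\beta_1,\dots,\beta_n$ be ovals of the real curves $C_q$. Let $H_1,\dots,H_N$ be functions of the form $H(z_i,z_j;z_k,z_l)$, each with four distinct indices. Put
\begin{align*}
F^o&=\det(\tfrac12Y)^N\int_{\beta_1\times\dots\times\beta_n}\ \prod_{r=1}^N\tfrac12H_r\ \prod_{k=1}^n\omega_{a_k}(z_k),\\
F&=\det(Y)^N\int_{C_q^n}\ \prod_{r=1}^NH_r\ \prod_{k=1}^n\frac{i}{2\pi}\,\omega_{a_k}(z_k)\wedge\bar\omega_{\beta_k}(z_k).
\end{align*}
For all $j$ and $m$, the coefficient of $q^j\bar q^{\,0}\prod(\log|q_e|^2)^{m_e}$ in $F$ is a single-valued projection of the coefficient of $q^j\prod(\log|q_e|)^{m_e}$ in $F^o$.
\end{thm}

\begin{proof}
The two products of Green functions, with their determinant factors, are matched on $X_n$ by Lemma \ref{lem:pull}. Apply the second statement of Theorem \ref{thm:push} $n$ times.
\end{proof}

\section{Modular graph functions}\label{sec:genusone}

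In this section $g=1$. We first deduce (I) and (II), and then use (I) to prove (III).

\subsection{Expansions at the cusp}

\begin{prop}\label{prop:cusp}
For every graph $\Gamma$, the coefficients in \eqref{eq:exp} satisfy $d_{jkm}\in\Zsv$ and $(b_{jm},d_{j0m})\in\cR$.
\end{prop}

\begin{proof}
Since $Y=-\log|q|^2$, the first statement is a special case of Theorem \ref{thm:sv}.

Orient $\beta=\R_{>0}/q^\Z$ by increasing $x$. Then $\omega_\beta=dx/x$ and $\int_\beta\omega_\beta=\frac12Y$. By translation invariance, the mean of $G(x,\cdot)$ over $\beta$ is the same for all $x\in\beta$. It follows that $G^o(x,z)$ is the mean of $\frac12H(x,y;z,w)$ over $y,w\in\beta$. We insert this formula in $B_\Gamma$ and formula \eqref{eq:GH} in $D_\Gamma$, using two new points for each edge. This gives
\[
B_\Gamma=(-\log q)^{-n-3|E\Gamma|}F^o,\qquad D_\Gamma=(-\log|q|^2)^{-n-3|E\Gamma|}F,
\]
with $F^o$ and $F$ as in Theorem \ref{thm:openclosed}.
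\end{proof}

For example, let $\Gamma$ consist of two vertices joined by two edges, and put $a=-\log q$. Then
\begin{align*}
B_\Gamma&=\frac{a^2}{720}+\frac{\zeta(2)}3+\frac{2\zeta(3)}a-\frac{6\zeta(4)}{a^2}+\Bigl(2+\frac4a\Bigr)q+\cdots,\\
D_\Gamma&=\frac{Y^2}{720}+\frac{4\zeta(3)}Y+\Bigl(2+\frac4Y\Bigr)(q+\bar q)+\cdots.
\end{align*}

\subsection{Recollection: equivariant iterated Eisenstein integrals}
Let $\epsilon_{2k}$, $k\geq0$, be Tsunogai's derivations of the free Lie algebra on two generators. The $\mathfrak{sl}_2$-orbits of the $\epsilon_{2k}$ with $k\geq2$ generate the Lie algebra of a pro-unipotent group $\cU$ over $\Q$, on which $SL_2$ acts. We embed $SL_2(\Z)$ in $SL_2(\C)$ through its action on $\log q=2\pi i\tau$. Let $J(\tau)\in\cU(\C)$ be the generating series of regularized iterated Eisenstein integrals. We use two facts from \cite{HM,B4}.
\begin{enumerate}
\item[(E1)] For $u\in\Q[\cU]$, the function $u(J)$ lies in $\Q[[q]][\log q]$ and has constant term $u(1)$. For $\gamma\in SL_2(\Z)$ we have $J(\gamma\tau)=\gamma(J(\tau))\,C_\gamma$ with $C_\gamma$ constant. The pairs $(\gamma,C_\gamma)$ are Zariski dense in $SL_2\times\cU$.
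\item[(E2)] There is an automorphism $\psi$ of the scheme $\cU$, defined over $\Zsv$, such that $\Jeq=J\,\psi(\bar J)$ satisfies $\Jeq(\gamma\tau)=\gamma(\Jeq(\tau))$. In Brown's notation, $\psi(x)=(b^{\rm sv})^{-1}\phi^{\rm sv}(x)^{-1}$.
\end{enumerate}
Brown's algebra $\mathcal{MI}^E$ is spanned over $\Zsv$ by the components of $\Jeq$ in the frame attached to the points $\log q$ and $-\log\bar q$ of $\PP^1$. It is bigraded by modular weights, and $\mathbb L=\log|q|$ has weights $(-1,-1)$. Let $g_\tau\in SL_2(\C)$ carry the two fixed points of the diagonal torus to $\log q$ and $-\log\bar q$. Then the elements of weights $(0,0)$ in $\mathcal{MI}^E[\mathbb L^{\pm1}]$ are the functions
\begin{equation}\label{eq:MI}
u\bigl(g_\tau^{-1}\Jeq(\tau)\bigr),\qquad u\in\Zsv\otimes\Q[\cU]\ \text{ invariant under the diagonal torus}.
\end{equation}

Let $\cE$ be the $\C$-algebra generated by $\tau$ and the functions $u(J)$. Let $\cK$ be generated by $\cE$, its complex conjugate and $1/\im\tau$.

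\subsection{Recollection: the elliptic KZB connection}
For $n\geq2$, let $\bar{\mathfrak t}_{1,n}$ be the elliptic braid Lie algebra of \cite{CEE}. It has generators $\mathsf x_i,\mathsf y_i$ with $\sum\mathsf x_i=\sum\mathsf y_i=0$, and it is bigraded by the degrees in $\mathsf x$ and $\mathsf y$. The elements $\mathsf t_{ij}=[\mathsf x_i,\mathsf y_j]$, $i<j$, form a basis in bidegree $(1,1)$. Let $\vartheta$ be the odd theta function with $\vartheta'(0)=1$. The KZB equations at fixed $\tau$ are
\[
\p_{z_j}F=K_jF,\qquad K_j=-\mathsf y_j+\sum_{l\neq j}k(z_j-z_l,\ad\mathsf x_j)\,\mathsf t_{jl},\qquad
k(z,x)=\frac{\vartheta(z+x)}{\vartheta(z)\vartheta(x)}-\frac1x .
\]
We normalize the solution by $F\sim\prod_{j\geq2}\bigl(c\,(z_j-z_1)\bigr)^{\mathsf t_{1j}+\dots+\mathsf t_{j-1,j}}$ for $0<z_2-z_1\ll\dots\ll z_n-z_1\ll1$, where $c=c(\tau)\neq0$. We use the following facts.
\begin{enumerate}
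\item[(K1)] Continue $F$ along a loop $\gamma$ in the space of configurations on $E_\tau$ modulo translations, which shifts each $z_j$ by an element of $m_j\tau+\Z$. The result is $e^{-2\pi i\sum m_j\mathsf x_j}F\,\mu(\gamma)$. The map $\mu$ identifies the unipotent completion of the fundamental group with the pro-unipotent group of $\bar{\mathfrak t}_{1,n}$ \cite{Be,CEE}. On abelianizations its determinant does not depend on $\tau$.
\item[(K2)] For a suitable $c(\tau)$, all coefficients of $\mu(\gamma)$ lie in $\cE$. Indeed, $\mu$ is given by universal formulas in the KZ associator and the two monodromies for $n=2$. These two series satisfy a linear differential equation in $\tau$, whose terms are constant multiples of $\epsilon_0$ and Eisenstein series times the $\epsilon_{2k}$, $k\geq1$ \cite{CEE,En}. The term with $\epsilon_2$ is a multiple of $\ad\mathsf t_{12}$, and it is removed by the choice of $c$.
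\item[(K3)] For fixed $j$, the elements $\mathsf y_j$ and $(\ad\mathsf x_j)^r\mathsf t_{jl}$, with $r\geq0$ and $l\neq j$, generate a free Lie algebra. This follows by Lazard elimination, because the kernel of forgetting the point $j$ is the graded Lie algebra of the fundamental group of the punctured torus \cite{Be}.
\end{enumerate}

\subsection{Brown's conjecture}
The next proposition is close to the result announced by Panzer. What matters for us is that only the iterated integrals $u(J)$ occur in it.

\begin{prop}\label{prop:K}
For every graph $\Gamma$, the function $D_\Gamma$ belongs to $\cK$.
\end{prop}

\begin{proof}
By \eqref{eq:GH}, it suffices to treat the mean over $E_\tau^n$ of a product of functions $H$.

Define an automorphism $\sigma$ by $\sigma\circ\bar\mu=\mu$. By (K1) and (K2), $\mu$ is invertible over $\cE$ on each nilpotent quotient. Hence $\sigma$ is defined over $\cK$. The function $M=F\,\sigma(\bar F)^{-1}$ is single-valued in the variables $z_j\in\C/\Z$, and it satisfies $\p_{z_j}M=K_jM$. The translation $\Delta_j\colon z_j\mapsto z_j+\tau$ acts by
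\[
\Delta_jM=e^{-2\pi i\mathsf x_j}\,M\,e^{-2\pi i\sigma(\mathsf x_j)} .
\]
Let $\cS$ be the $\cK$-span of the coefficients of $M$. It is an algebra on which each $\Delta_j$ acts locally unipotently. Its elements thus grow at most polynomially in the $\im z_j$, and they grow logarithmically at the diagonals. By Liouville's theorem, a function with this growth which is antiholomorphic in $z_j\in\C/\Z$ does not depend on $z_j$.

In the asymptotic zone we have $M\sim\prod_j|c\,(z_j-z_1)|^{2(\mathsf t_{1j}+\dots+\mathsf t_{j-1,j})}$. Comparing holomorphic derivatives and asymptotics, we find that $\im(z_i-z_j)$ is a linear combination of the coefficients of $M$ in bidegree $(0,1)$. In the same way, the coefficient of $\mathsf t_{ij}$ is $\log|c\,\vartheta(z_i-z_j)|^2$. Up to a function of $\tau$, the Green function $G(z,0)$ equals $-\log|\vartheta(z)|^2+2\pi(\im z)^2/\im\tau$. The functions of $\tau$ cancel in $H$, so that $H\in\cS$.

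Let $f\in\cS$ be doubly periodic in all variables, and fix $j$. By (K3) and the argument of Proposition \ref{prop:algebras}(3), for every linear form $w$ there is a $w'$ such that
\[
w'(\mathsf y_ju)=-w(u),\qquad w'\bigl(((\ad\mathsf x_j)^r\mathsf t_{jl})\,u\bigr)=0\qquad\text{for all }u,r,l .
\]
Then $\p_{z_j}w'(M)=w(M)$. Hence $f=\p_{z_j}\Psi$ for some $\Psi\in\cS$. The difference $\Delta_j\Psi-\Psi$ is antiholomorphic in $z_j$, and so it does not depend on $z_j$. We apply the Stokes formula to $\Psi\,d\bar z_j$ on a fundamental domain. The punctures do not contribute, and we get
\[
\int_{E_\tau}f\,\frac{d^2z_j}{\im\tau}=\frac{\Delta_j\Psi-\Psi}{\tau-\bar\tau}\in\cS .
\]
After $n$ steps we arrive at an element $\sum_rk_r\,w_r(M)$ of $\cS$, with $k_r\in\cK$, which does not depend on any $z_j$. Its constant term in the asymptotic zone, taken with respect to the variables $c\,(z_j-z_1)$, shows that it equals $\sum_rk_r\,w_r(1)\in\cK$.
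\end{proof}

\begin{prop}\label{prop:MI}
Let $D\in\cK$ be modular invariant. Suppose that its expansion in $q$, $\bar q$ and $(\log|q|^2)^{\pm1}$ has coefficients in $\Zsv$. Then $D$ is of the form \eqref{eq:MI}.
\end{prop}

\begin{proof}
By (E2) we have $\bar J=\psi^{-1}(J^{-1}\Jeq)$. Therefore $D=Q(\log q,-\log\bar q,J,\Jeq)$, where $Q(p,p',x,x')$ is a regular function of $p\neq p'$ in $\C$ and of $x,x'\in\cU$. For fixed $\tau$, consider the rational function
\[
(\gamma,C)\mapsto Q\bigl(\gamma(\log q),\,\gamma(-\log\bar q),\,\gamma(J)\,C,\,\gamma(\Jeq)\bigr)
\]
on $SL_2\times\cU$. It takes the value $D(\tau)$ at all pairs $(\gamma,C_\gamma)$. By (E1) it is constant. Fix $\gamma_0\in SL_2$ which moves the two fixed points of the torus to finite points. Taking $\gamma=\gamma_0g_\tau^{-1}$ and $C=\gamma(J)^{-1}$, we get
\[
D=u(g_\tau^{-1}\Jeq)
\]
with $u\in\C[\cU]$ independent of $\tau$. This holds for every choice of $g_\tau$, so we may replace $u$ by its torus invariant part.

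It remains to show that $u$ is defined over $\Zsv$. Choose $g_\tau$ with entries in $\Q[\log q,\log\bar q,1/\log|q|^2]$. In the expansion at the cusp, set $\bar q$ and $\log\bar q$ formally equal to zero, and write $L=\log q$. Then $g_\tau$ becomes an element $g\in SL_2(\Q[L^{\pm1}])$, and $D$ becomes $u'(J)$, where
\[
u'(x)=u\bigl(g^{-1}(x\,\psi(1))\bigr).
\]
Evaluation at $J$ is a $\Q$-linear map $\Q[L^{\pm1}][\cU]\to\Q[[q]][L^{\pm1}]$. It is injective, since by (E1) the points $(\log q,J(\tau))$ are Zariski dense. By assumption $u'(J)$ has coefficients in $\Zsv$. Applying all $\Q$-linear forms on $\C$ which vanish on $\Zsv$, we see that $u'$ is defined over $\Zsv[L^{\pm1}]$. The substitution which turns $u$ into $u'$ is invertible over this ring. Hence $u$ is defined over $\Zsv$.
\end{proof}

Propositions \ref{prop:cusp}, \ref{prop:K} and \ref{prop:MI} together give the following result.

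\begin{thm}\label{thm:final}
For every graph $\Gamma$, all coefficients $d_{jkm}$ of $D_\Gamma$ lie in $\Zsv$. For all $j$ and $m$, the coefficient $d_{j0m}$ is a single-valued projection of the coefficient $b_{jm}$ of $B_\Gamma$. The function $D_\Gamma$ belongs to $\mathcal{MI}^E[\mathbb L^{\pm1}]$. In particular, conjectures {\rm(I)}, {\rm(II)} and {\rm(III)} hold.
\end{thm}

\begin{rem}
The conjectures have variants for modular graph \emph{forms} of non-zero modular weight, and for open string integrals over ordered configurations \cite{DDD,GKMSV}. These variants are not treated here.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ARTW} A. Alekseev, C. A. Rossi, C. Torossian, T. Willwacher, \emph{Logarithms and deformation quantization}, Invent. Math. 206 (2016).

\bibitem{Ba} D. Barlet, \emph{D\'eveloppement asymptotique des fonctions obtenues par int\'egration sur les fibres}, Invent. Math. 68 (1982).

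\bibitem{Be} R. Bezrukavnikov, \emph{Koszul DG-algebras arising from configuration spaces}, Geom. Funct. Anal. 4 (1994).

\bibitem{BSZ} J. Broedel, O. Schlotterer, F. Zerbini, \emph{From elliptic multiple zeta values to modular graph functions: open and closed strings at one loop}, JHEP 01 (2019), 155.

\bibitem{B1} F. Brown, \emph{Polylogarithmes multiples uniformes en une variable}, C. R. Math. Acad. Sci. Paris 338 (2004).

\bibitem{B2} F. Brown, \emph{Multiple zeta values and periods of moduli spaces $\overline{\mathfrak M}_{0,n}$}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{B3} F. Brown, \emph{Single-valued motivic periods and multiple zeta values}, Forum Math. Sigma 2 (2014).

\bibitem{B4} F. Brown, \emph{A class of nonholomorphic modular forms II: equivariant iterated Eisenstein integrals}, Forum Math. Sigma 8 (2020).

\bibitem{BD} F. Brown, C. Dupont, \emph{Single-valued integration and superstring amplitudes in genus zero}, Comm. Math. Phys. 382 (2021).

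\bibitem{CEE} D. Calaque, B. Enriquez, P. Etingof, \emph{Universal KZB equations: the elliptic case}, in: Algebra, arithmetic, and geometry, Vol. I, Progr. Math. 269 (2009).

\bibitem{DD} E. D'Hoker, W. Duke, \emph{Fourier series of modular graph functions}, J. Number Theory 192 (2018).

\bibitem{DG} E. D'Hoker, M. B. Green, \emph{Absence of irreducible multiple zeta-values in melon modular graph functions}, Commun. Number Theory Phys. 14 (2020).

\bibitem{DGGV} E. D'Hoker, M. B. Green, \"O. G\"urdo\u{g}an, P. Vanhove, \emph{Modular graph functions}, Commun. Number Theory Phys. 11 (2017).

\bibitem{DGP} E. D'Hoker, M. B. Green, B. Pioline, \emph{Asymptotics of the $D^8R^4$ genus-two string invariant}, Commun. Number Theory Phys. 13 (2019).

\bibitem{DS} E. D'Hoker, O. Schlotterer, \emph{Identities among higher genus modular graph tensors}, Commun. Number Theory Phys. 16 (2022).

\bibitem{DDD} D. Dorigoni, M. Doroudiani, J. Drewitt, M. Hidding, A. Kleinschmidt, N. Matthes, O. Schlotterer, B. Verbeek, \emph{Modular graph forms from equivariant iterated Eisenstein integrals}, JHEP 12 (2022), 162.

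\bibitem{En} B. Enriquez, \emph{Elliptic associators}, Selecta Math. 20 (2014).

\bibitem{GKMSV} J. E. Gerken, A. Kleinschmidt, C. R. Mafra, O. Schlotterer, B. Verbeek, \emph{Towards closed strings as single-valued open strings at genus one}, J. Phys. A 55 (2022).

\bibitem{GKS} J. E. Gerken, A. Kleinschmidt, O. Schlotterer, \emph{Generating series of all modular graph forms from iterated Eisenstein integrals}, JHEP 07 (2020), 190.

\bibitem{HM} R. Hain, M. Matsumoto, \emph{Universal mixed elliptic motives}, J. Inst. Math. Jussieu 19 (2020).

\bibitem{I} T. Ichikawa, \emph{Generalized Tate curve and integral Teichm\"uller modular forms}, Amer. J. Math. 122 (2000).

\bibitem{IN} Y. Ihara, H. Nakamura, \emph{On deformation of maximally degenerate stable marked curves and Oda's problem}, J. Reine Angew. Math. 487 (1997).

\bibitem{Kn} F. Knudsen, \emph{The projectivity of the moduli space of stable curves, II}, Math. Scand. 52 (1983).

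\bibitem{Ko} T. Kohno, \emph{On the holonomy Lie algebra and the nilpotent completion of the fundamental group of the complement of hypersurfaces}, Nagoya Math. J. 92 (1983).

\bibitem{MD} Yu. Manin, V. Drinfeld, \emph{Periods of $p$-adic Schottky groups}, J. Reine Angew. Math. 262/263 (1973).

\bibitem{SS} O. Schlotterer, O. Schnetz, \emph{Closed strings as single-valued open strings: a genus-zero derivation}, J. Phys. A 52 (2019).

\bibitem{Sc} O. Schnetz, \emph{Graphical functions and single-valued multiple polylogarithms}, Commun. Number Theory Phys. 8 (2014).

\bibitem{St} S. Stieberger, \emph{Closed superstring amplitudes, single-valued multiple zeta values and the Deligne associator}, J. Phys. A 47 (2014).

\bibitem{VZ} P. Vanhove, F. Zerbini, \emph{Single-valued hyperlogarithms, correlation functions and closed string amplitudes}, Adv. Theor. Math. Phys. 26 (2022).

\bibitem{ZZ} D. Zagier, F. Zerbini, \emph{Genus-zero and genus-one string amplitudes and special multiple zeta values}, Commun. Number Theory Phys. 14 (2020).

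\bibitem{Z} F. Zerbini, \emph{Single-valued multiple zeta values in genus 1 superstring amplitudes}, Commun. Number Theory Phys. 10 (2016).

\end{thebibliography}

\end{document}
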